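\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\eee}{\mathrm e}
\newcommand{\vep}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\begin{document}

\title[Fluctuations of the chromatic number]{Fluctuations of the chromatic number of dense Erd\H{o}s--R\'enyi random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the chromatic number of $G(n,1/2)$. Let $n^\theta$ be the expected number of independent sets of the typical maximum size. The Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith predicts fluctuations of order $n^{\max(\theta,1-\theta)/2+o(1)}$. We prove the upper bound in this conjecture for all $n$. In particular, the exponent $1/2$ in the bound of Shamir and Spencer can be replaced by $1/4+o(1)$ along an infinite sequence of $n$.
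\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Description of the model}
This note is about the concentration of the chromatic number of a dense random graph. Let $E$ be the set of pairs in $[n]=\{1,\dots,n\}$, and let $(\vep_e)_{e\in E}$ be independent with
$$
\P[\vep_e=1]=\P[\vep_e=0]=\tfrac12 .
$$
The pairs with $\vep_e=1$ are the edges of $G=G(n,1/2)$. For a partition $\pi$ of $[n]$, let $M(\pi)\subset E$ consist of the pairs that lie inside a class of $\pi$. We call $\pi$ a \emph{colouring} of $G$ if $M(\pi)$ contains no edge. The chromatic number $\chi=\chi(G)$ is the least number of classes in a colouring.

The behaviour of $\chi$ is tied to that of the largest independent sets. Put
$$
\alpha_0:=2\log_2n-2\log_2\log_2n+2\log_2(\eee/2)+1,\qquad \alpha:=\lfloor\alpha_0\rfloor,
$$
and define $\mu=\mu(n)$, $\theta=\theta(n)$ and $\lambda=\lambda(n)$ by
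\begin{equation}
\mu:=\binom n\alpha2^{-\binom\alpha2}=n^\theta,\qquad \lambda:=\tfrac12\max(\theta,1-\theta).
\end{equation}
Stirling's formula gives $\theta=\alpha_0-\alpha+o(1)$. So $\theta$ sweeps through $[0,1]$ again and again, and $\lambda$ moves back and forth between $1/2$ and $1/4$.

Bollob\'as \cite{Bol88} found the first order asymptotics of $\chi$, and Heckel \cite{Hec18} located it up to $o(n/\log^2n)$. Much less is known about the width of its distribution, a question raised by Bollob\'as and Erd\H{o}s, see \cite{Bol04}. Shamir and Spencer \cite{SS} showed in 1987 that the width is $O(\sqrt n)$. Alon improved this to $O(\sqrt n/\log n)$, see \cite{Scott}. The first polynomial lower bound is due to Heckel \cite{Hec21}. Heckel and Riordan \cite{HR} sharpened it as follows. Fix $\theta_0>0$. Then for every large $n$ with $\theta(n)<1-\theta_0$ there is $n'=(1+o(1))n$ such that
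\begin{equation}\label{eq:HR}
\V(\chi(G(n',1/2)))\ge c\,\mu(n')/\log^2n',
\end{equation}
where $c=c(\theta_0)>0$. (They bound the length of any interval of probability at least $0.9$, and \eqref{eq:HR} follows by Chebyshev's inequality.)

The Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith, stated in \cite{HR}, has two parts. The first says that $\chi$ lies with high probability in an interval of length $n^{\lambda+o(1)}$. The second says that intervals of length $n^{\lambda-c}$, $c>0$, have vanishing probability. The closest work on the first part is by Heckel and Panagiotou \cite{HP}, who consider colourings with bounded classes. For classes of size at most $\alpha-2$ they prove two-point concentration in $G(n,m)$. For classes of size at most $\alpha-1$ they locate the least number of colours up to $O(n^{0.99})$, provided that $\theta$ is not too small. To our knowledge, no bound $n^{1/2-c}$ on the width of $\chi$ itself was known along any sequence of $n$. Here we prove the first part of the conjecture.

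Our second moment computation resembles that of Kabluchko, L\"owe and Schubert \cite{KLS} for Ising models on dense random graphs. They use that a function of a two-valued variable is affine, and so obtain exact formulas for the first two moments of a partition function $Z$. The two replicas interact only through their overlap. Treating typical and atypical overlaps separately, they show that $Z/\E Z\to1$, and the quenched fluctuations can then be read off from annealed quantities.

Like them, we separate typical and atypical overlaps, with $Z$ a number of colourings, that is, a partition function of the Potts antiferromagnet at zero temperature. Now $Z/\E Z$ does not tend to $1$. However, exposing one edge at a time gives two inequalities that remain useful. The first bounds the variance of $\chi$ by the gap between its quenched and annealed locations. The second bounds this gap by the \emph{logarithm} of a normalized second moment.

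\subsection{Main results}
Fix $\theta_0\in(0,1/2)$. In the four theorems below, and in their proofs, $n$ is large and satisfies
\begin{equation}\label{eq:range}
\theta_0\le\theta(n)\le1-\theta_0 .
\end{equation}
Constants may depend on $\theta_0$, and $o(1)$ terms are uniform under \eqref{eq:range}. We write $L:=\log n$.

\begin{theorem}\label{thm:main}
We have
$$
\V(\chi)\le C L^2\Big(\mu+\frac n\mu\Big).
$$
\end{theorem}

\begin{corollary}\label{cor:zigzag}
As $n\to\infty$ through all integers, $\V(\chi)\le n^{2\lambda+o(1)}$. Hence $\chi$ lies with high probability in an interval of length $n^{\lambda+o(1)}$. Moreover, for every $x\in[1/2,1)$ there is a sequence of $n$ along which $\theta\to x$ and $\V(\chi)=n^{x+o(1)}$.
\end{corollary}

In particular, the standard deviation of $\chi$ has no single growth exponent. Every exponent between $1/4$ and $1/2$ occurs along a subsequence.

The proof goes through a precise location of $\chi$. Let $a:=\alpha-1$ and
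$$
\mu_j:=\frac{n^j}{j!}2^{-\binom j2},\qquad f(x):=x+(1-x)\log(1-x),\quad 0\le x\le1 .
$$
A \emph{profile} is a vector $k=(k_0,\dots,k_{a-1})\in[0,\infty)^a$, where $k_i$ stands for the number of classes of size $a-i$. Define
$$
\Phi(k):=\sum_ik_i\log\frac{\eee\mu_{a-i}}{k_i}-n,\qquad
\psi(\ell):=\log\frac{\eee\mu_a}{\ell}-\frac n\ell f\Big(\frac{a\ell}n\Big).
$$
Up to small errors, $\Phi(k)$ is the logarithm of the expected number of colourings with profile $k$. Likewise, $\ell\psi(\ell)$ is the logarithm of the expected number of families of $\ell$ disjoint independent $a$-sets. Let $\ell_*$ be the unique zero of $\psi$ in $(0,n/a)$, and put
\begin{equation}\label{eq:Kstar}
K^*:=\min\Big\{\sum_ik_i:\ \sum_i(a-i)k_i=n,\ k_0\le\ell_*,\ \Phi(k)\ge0\Big\}.
\end{equation}

\begin{theorem}\label{thm:location}
We have $\E\chi=K^*+O(\mu+n/\mu)$.
\end{theorem}

\begin{remark}
The constraint $k_0\le\ell_*$ matters only for small $\theta$. In that range the unconstrained optimal profile asks for more disjoint independent $a$-sets than $G$ contains. This obstruction was noticed in \cite{HP}.
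\end{remark}

Theorems \ref{thm:main} and \ref{thm:location} follow from two further results. The first uses only first moments.

\begin{theorem}\label{thm:gap}
There is $\beta=\beta(n)>0$ of order $L^2$ such that
$$
\V(\chi)\le2\beta(\E\chi-K^*)+C(L^2\mu+\sqrt n).
$$
\end{theorem}

The second takes the place of the statement $Z/\E Z\to1$.

\begin{theorem}\label{thm:second}
There is an integer profile $k$ with $\sum_i(a-i)k_i=n$ and $\sum_ik_i\le K^*$ such that the number $Z$ of colourings of $G$ with profile $k$ satisfies
$$
\E\Big[\frac Z{\E Z}\log\frac Z{\E Z}\Big]\le C\Big(\frac n\mu+n^{1/3}\Big).
$$
\end{theorem}

Section 2 contains the two general inequalities. In Section 3 we find the optimal profile and derive the formulas for one and two replicas. The theorems are proved in Section 4.

\section{Technical preparation}
In the next two lemmas $E$ may be any finite set, and $\vep$ is uniform on $\{0,1\}^E$. We fix an order on $E$ and write $\vep_{<e}$ for the coordinates before $e$. Shannon entropy is denoted by $H$. The binary entropy function $h$ satisfies
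\begin{equation}\label{eq:pinsker}
h(\tfrac12+x)\le\log2-2x^2 .
\end{equation}

The first lemma is a discrete counterpart of the principle that extremal Gaussian fields are superconcentrated, see Chatterjee \cite{Cha} and Ding, Eldan and Zhai \cite{DEZ}.

\begin{lemma}\label{lem:var}
Let $F=F(\vep)$ be a real number and $M=M(\vep)$ a subset of $\{e:\vep_e=0\}$. Suppose that changing one coordinate $\vep_e$ from $0$ to $1$ always changes $F$ by an amount in $[0,\mathbf 1\{e\in M(\vep)\}]$. Then
$$
\V(F)\le2\big(H(M)-\E|M|\log2\big).
$$
\end{lemma}

\begin{proof}
Put $m_e:=\P[e\in M\mid\vep_{<e}]\le1/2$. Since $\vep_e$ takes two values, we can linearize:
$$
\E[F\mid\vep_{<e},\vep_e]=\E[F\mid\vep_{<e}]+B_e(\vep_e-\tfrac12),
$$
where $B_e$ depends on $\vep_{<e}$ only. By independence and the hypothesis,
$$
0\le B_e\le\P[e\in M\mid\vep_{<e},\vep_e=0]=2m_e .
$$
Martingale increments are orthogonal, so $\V(F)=\frac14\sum_e\E B_e^2\le\sum_e\E m_e^2$.

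Condition on $\vep_{<e}$. If $e\in M$, then $\vep_e=0$. Given $e\notin M$, the probability of $\vep_e=1$ is $1/(2(1-m_e))$. Hence the chain rule and \eqref{eq:pinsker} give
$$
H(\vep\mid M)\le\sum_e\E\Big[(1-m_e)\,h\Big(\frac1{2(1-m_e)}\Big)\Big]
\le\sum_e\E\Big[(1-m_e)\log2-\frac{m_e^2}2\Big].
$$
The left-hand side equals $|E|\log2-H(M)$, and $\sum_e\E m_e=\E|M|$. The claim follows.
\end{proof}

The second lemma turns a weak second moment bound into a statement about typical graphs. This is usually done with a concentration inequality, following Frieze \cite{Fri}, which would lose too much here. We use a sequential coupling in the manner of Marton \cite{Mar}. Planting plays a related role in the proof of the spread lemma in \cite{MNSZ}.

Let $\mathcal M$ be a non-empty family of subsets of $E$, all of the same size, and let
$$
Z:=\sum_{M\in\mathcal M}\prod_{e\in M}(1-\vep_e),\qquad W:=\frac Z{\E Z}.
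$$
In the \emph{planted model}, $M$ is uniform in $\mathcal M$, and $\vep^*$ arises from an independent uniform vector by setting the coordinates in $M$ to zero. The law of $\vep^*$ has density $W$ with respect to the uniform law. Hence $\E[W\log W]=\E\log W(\vep^*)$.

\begin{lemma}\label{lem:repair}
We have
$$
\E\min_{M\in\mathcal M}\sum_{e\in M}\vep_e\le2\,\E[W\log W].
$$
\end{lemma}

\begin{proof}
In the planted model put $\xi_e:=\P[e\in M\mid\vep^*_{<e}]$. Then $\P[\vep_e^*=1\mid\vep^*_{<e}]=(1-\xi_e)/2$. By the chain rule and \eqref{eq:pinsker},
$$
\E[W\log W]=|E|\log2-H(\vep^*)\ge\tfrac12\sum_e\E\xi_e^2 .
$$
Let $(U_e)$ be uniform on $[0,1]$, independent of each other and of $(M,\vep^*)$. Set $\vep'_e=1$ if $\vep^*_e=1$ or $U_e\le\xi_e/(1+\xi_e)$, and set $\vep'_e=0$ otherwise. Given $\vep^*_{<e}$ and $U_{<e}$, the probability of $\vep'_e=1$ is
$$
\frac{1-\xi_e}2+\frac{1+\xi_e}2\cdot\frac{\xi_e}{1+\xi_e}=\frac12 .
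$$
Thus $\vep'$ is uniform. Since $\vep^*_e=0$ for $e\in M$, we have $\P[e\in M,\vep'_e=1]=\E[\xi_e^2/(1+\xi_e)]$. Summing over $e$ proves the lemma.
\end{proof}

We close this section with elementary estimates. Put $\kappa:=2/\log2=2.885\ldots$. We have $a=(\kappa+o(1))L$, $2^a\asymp n^2/L^2$, $\mu_\alpha\sim\mu$ and $\mu_{j-1}/\mu_j=j2^{j-1}/n$. Therefore
\begin{equation}\label{eq:mu}
\mu_a\asymp\frac{\mu n}L,\qquad\sum_{j>a}\mu_j=O(\mu),\qquad\mu_{a-i}=\mu_aq^ig_i\quad(0\le i<a),
\end{equation}
where
$$
q:=\frac{a2^{a-1}}n\asymp\frac nL,\qquad g_i:=2^{-\binom i2}\prod_{j<i}\Big(1-\frac ja\Big).
$$
The series $f(x)=\sum_{j\ge2}x^j/(j(j-1))$ shows that $f(x)/x^2$ increases from $1/2$ to $1$, and that
\begin{equation}\label{eq:fprime}
-\log(1-x)=f'(x)\ge2f(x)/x .
\end{equation}
Write $(n)_v=n(n-1)\cdots(n-v+1)$. Comparing $\sum_{j<v}\log(1-j/n)$ with an integral gives
\begin{equation}\label{eq:falling}
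\eee^{-v}\le\eee^{-nf(v/n)}\le\frac{(n)_v}{n^v}\le\eee n\,\eee^{-nf(v/n)},\qquad0\le v\le n .
\end{equation}

\section{First and second moments}
We begin with the constraint on classes of size $a$.

\begin{lemma}\label{lem:packing}
The function $\psi$ is strictly decreasing on $(0,n/a]$ and has a zero $\ell_*\asymp n/L$. The largest number $N$ of disjoint independent $a$-sets in $G$ satisfies $\E(N-\ell_*)_+=O(L)$.
\end{lemma}

\begin{proof}
Monotonicity holds because $f(x)/x$ increases. For $x$ bounded away from zero, \eqref{eq:mu} gives
\begin{equation}\label{eq:psi}
\psi(xn/a)=\big(\theta-\kappa f(x)/x+o(1)\big)L .
\end{equation}
This is positive for a small constant $x$ and negative for $x=1$, which locates the zero. By \eqref{eq:falling}, for integers $\ell_*\le\ell\le n/a$,
$$
\P[N\ge\ell]\le\frac{(n)_{a\ell}}{n^{a\ell}}\frac{\mu_a^\ell}{\ell!}\le\eee n\,\eee^{\ell\psi(\ell)}\le\eee n\,\eee^{-\ell\log(\ell/\ell_*)}\le\eee n\,\eee^{-(\ell-\ell_*)} .
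$$
The bound on the expectation follows.
\end{proof}

For $b\in[1,8]$ and $\rho\in[0,1]$ define a probability distribution $\zeta$ on $\{0,1,\dots\}$ by
$$
\omega_0:=\rho,\qquad\omega_i:=b^i2^{-\binom i2}\ \ (i\ge1),\qquad\Omega:=\sum_i\omega_i,\qquad\zeta_i:=\frac{\omega_i}\Omega .
$$
We write $\langle\cdot\rangle$ for averages over $i$ with respect to $\zeta$. The conditional mean of $i$ given $i\ge1$ increases with $b$. It equals $1.48\ldots$ at $b=1$ and $1.92\ldots$ at $b=2$. At $b=8$ we have $\langle i\rangle\ge7/2$, because the weights $2^{i(7-i)/2}$ are symmetric about $7/2$.

\begin{lemma}\label{lem:profile}
The minimum in \eqref{eq:Kstar} is attained at a profile $\bar k$ with $\Phi(\bar k)=0$ and
$$
\bar k_0=\rho c,\qquad\bar k_i=cb^ig_i\quad(i\ge1),
$$
where $b\in[1,8]$, $c\asymp n/L$, and $\rho\le1$ is bounded away from zero. Moreover,
\begin{equation}\label{eq:mean}
\theta+\langle i\rangle=\kappa+o(1).
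\end{equation}
There are positive $\beta\asymp L^2$ and $\gamma\sim L$ such that every profile $k$ satisfies
\begin{equation}\label{eq:tangent}
\Phi(k)\le\beta\Big(\sum_ik_i-K^*\Big)+\gamma\Big(n-\sum_i(a-i)k_i\Big)+(k_0-\ell_*)\log\frac1\rho .
\end{equation}
\end{lemma}

\begin{proof}
For $b\in[1,8]$ put $\bar k_0:=\min(c,\ell_*)$ and $\bar k_i:=cb^ig_i$ for $i\ge1$. Here $c$ is the unique number for which $\sum_i(a-i)\bar k_i=n$. It is continuous in $b$ and of order $n/L$. So $\rho:=\bar k_0/c$ is bounded away from zero. Let $\bar K:=\sum_i\bar k_i$. By dominated convergence, uniformly in $b$,
\begin{equation}\label{eq:approx}
a\bar K\sim n,\qquad\sum_i2^i\big|\bar k_i/\bar K-\zeta_i\big|=o(1).
\end{equation}
Put $w:=\log(\mu_a/c)=\theta L+O(1)$, $\gamma:=\log(q/b)$ and $\beta:=w+a\gamma$. By \eqref{eq:mu},
\begin{equation}\label{eq:gradient}
\log\frac{\mu_{a-i}}{\bar k_i}=w+i\gamma+\mathbf 1\{i=0\}\log\frac1\rho,\qquad w+i\gamma=\beta-\gamma(a-i).
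\end{equation}
It follows that $\Phi(\bar k)=\bar KL(\theta+\langle i\rangle-\kappa+o(1))$. This is negative at $b=1$ and positive at $b=8$. Choose $b$ with $\Phi(\bar k)=0$. Then \eqref{eq:mean} holds.

The function $\Phi$ is concave, and its gradient at $\bar k$ is given by \eqref{eq:gradient}. Also, $\bar k_0=\ell_*$ whenever $\rho<1$. The tangent plane at $\bar k$ therefore gives \eqref{eq:tangent} with $\bar K$ in place of $K^*$. This inequality shows that every profile admissible in \eqref{eq:Kstar} has $\sum_ik_i\ge\bar K$. Since $\bar k$ is admissible, $K^*=\bar K$.
\end{proof}

We now define the integer profile of Theorem \ref{thm:second}. Round every $\bar k_i$ down. This leaves $d\le a^2$ vertices uncovered. Then increase $k_1$ by $d$ and decrease $k_2$ by $d$. From now on $k$ denotes the resulting profile, and $K:=\sum_ik_i\le K^*$. It satisfies $\sum_i(a-i)k_i=n$, $k_0\le\ell_*$ and $k_0\asymp n/L$. Also $k_i=0$ for $i>I:=\lceil2\sqrt L\rceil$, because $\bar k_i<1$ there. The relations \eqref{eq:approx} hold with $k,K$ in place of $\bar k,\bar K$.

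Let $\mathcal P$ be the set of partitions with profile $k$, and let $Z$ count the colourings of $G$ in $\mathcal P$. Since $|\log\mu_j|=O(L^2)$ for $j\le a$, Stirling's formula gives
\begin{equation}\label{eq:EZ}
\log\E Z=\log\Big(\frac{n!}{n^n}\prod_i\frac{\mu_{a-i}^{k_i}}{k_i!}\Big)=\Phi(\bar k)+O(L^4)=O(L^4).
\end{equation}
For a class $D$ put $i(D):=a-|D|$. The next lemma will rule out intermediate overlaps.

\begin{lemma}\label{lem:middle}
We have $\zeta_0\le1/6$ and $\langle2^i\rangle\le32$. For each $\delta>0$ there is $c_\delta>0$ with the following property for large $n$. If $\mathcal T$ consists of $uK$ classes of a partition in $\mathcal P$, and $1/5\le u\le1-\delta$, then
\begin{equation}\label{eq:middle}
\frac1K\sum_{D\in\mathcal T}(\theta+i(D))-\kappa f(u)\ge c_\delta .
\end{equation}
\end{lemma}

\begin{proof}
If $b\ge2$, then $\zeta_0\le1/(1+b+b^2/2+b^3/8)\le1/6$. If $b<2$, then $2(1-\zeta_0)\ge\langle i\rangle>5/3$ by \eqref{eq:mean}, and again $\zeta_0\le1/6$.

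Using $\omega_{i+1}=b2^{-i}\omega_i$ for $i\ge1$, we find
\begin{align*}
\sum_i2^i\omega_i&=\rho+2b+2b(\Omega-\rho)\le2b(\Omega+1),\\
\sum_i2^{-i}\omega_i&=\rho+\frac{\Omega-\rho-b}b\le\frac{\Omega-1}b .
\end{align*}
The first line gives $\langle2^i\rangle\le32$. Both lines and Jensen's inequality give
\begin{equation}\label{eq:Q}
Q:=\log_2\langle2^i\rangle-\langle i\rangle\le\log_2\big(\langle2^i\rangle\langle2^{-i}\rangle\big)\le1+\log_2(1-\Omega^{-2}).
\end{equation}
As $\Omega$ is bounded, $1-Q$ is bounded below by a positive constant.

\step{Step 1: $u\le1/2$.} At most $(\zeta_0+o(1))K$ classes have $i(D)=0$. So the left-hand side of \eqref{eq:middle} is at least $\varphi(u)-o(1)$, where
$$
\varphi(u):=(1+\theta)u-\zeta_0-\kappa f(u).
$$
From $\psi(k_0)\ge0$ and \eqref{eq:psi} we get $\theta\ge\kappa f(\zeta_0)/\zeta_0-o(1)\ge\kappa\zeta_0/2-o(1)$. Hence $\varphi(\zeta_0)\ge-o(1)$ and$$
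\varphi(\tfrac12)=\frac32-\frac1{\log2}+\frac\theta2-\zeta_0\ge0.0573-\frac{1-\kappa/4}6-o(1)>0.01 .
$$
Since $\varphi$ is concave and $\zeta_0\le1/6$, it is bounded below by a positive constant on $[1/5,1/2]$.

\step{Step 2: $u\ge1/2$.} Put $y:=1-u\in[\delta,1/2]$. By Jensen's inequality, the average of $i(D)$ over the $yK$ classes outside $\mathcal T$ is at most $\log_2(\langle2^i\rangle/y)+o(1)$. So \eqref{eq:mean} gives
$$
\frac1K\sum_{D\in\mathcal T}(\theta+i(D))\ge\kappa-y\big(\kappa+Q+\log_2(1/y)\big)-o(1).
$$
On the other hand, $\kappa f(u)=\kappa(1-y)-2y\log_2(1/y)$. The difference is at least
$$
y(\log_2(1/y)-Q)-o(1)\ge\delta(1-Q)-o(1),
$$
and \eqref{eq:Q} finishes the proof.
\end{proof}

We turn to two replicas. Fix $\pi\in\mathcal P$ and let $\pi'$ be uniform in $\mathcal P$. Their \emph{overlap} is
$$
R=R(\pi,\pi'):=|M(\pi)\cap M(\pi')|=\sum_{D\in\pi,\,D'\in\pi'}\binom{|D\cap D'|}2 .
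$$
The indicator of a colouring is a product of factors $1-\vep_e$, so $\E Z^2/(\E Z)^2=\E\,2^R$.

When $k_0$ is close to $\ell_*$, this moment is inflated by rare graphs with too many unused independent $a$-sets. We correct for this with a penalty. It has the same purpose as the restriction to non-extendable sets in work on the independence number, see \cite{BH}. Let $A$ be the union of the classes of $\pi$ of size $a$. Let $\nu$ be the number of classes of $\pi'$ of size $a$ that are disjoint from $A$. Let $Y$ be the number of independent $a$-sets disjoint from $A$ in the graph $\vep^*$ in which $M(\pi)$ has been planted.

\begin{lemma}\label{lem:two}
For $W=Z/\E Z$ and every $t\ge0$,
$$
\E[W\log W]\le t\,\E Y+\log\E\big[2^R\eee^{-t\nu}\big].
$$
\end{lemma}

\begin{proof}
By symmetry we may fix the planted partition $\pi$. Jensen's inequality gives
$$
\E\log W(\vep^*)\le t\,\E Y+\log\E[W(\vep^*)\eee^{-tY}].
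$$
A given $\pi'$ is a colouring of $\vep^*$ with probability $2^{R-|M(\pi)|}$, and in that event $Y\ge\nu$. Now sum over $\pi'$ and divide by $\E Z=|\mathcal P|2^{-|M(\pi)|}$.
\end{proof}

Give the classes of $\pi'$ labels, each label having a fixed class size, and assign the vertices to the labels uniformly at random. We call the sets $D\cap D'$ \emph{cells}. A cell of size $m$ is \emph{small} if $2\le m<0.9a$ and \emph{big} if $m\ge0.9a$. It is \emph{full} if $m=a$. Every class contains at most one big cell.

A \emph{pattern} is a set $\mathcal S$ of triples $(D,D',m)$, in which the pairs $(D,D')$ of a class of $\pi$ and a label are distinct. It \emph{occurs} if $|D\cap D'|=m$ for all its triples. Put
$$
y_m:=\binom am^2\frac1{\mu_m}.
$$

\begin{lemma}\label{lem:cells}
If the sizes in a pattern $\mathcal S$ add up to $v\le n$, then
\begin{equation}\label{eq:pattern}
\P[\mathcal S\text{ occurs}]\prod_{\mathcal S}2^{\binom m2}\le\frac{n^v}{(n)_v}\prod_{\mathcal S}y_m .
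\end{equation}
For every constant $B\ge1$, and uniformly in $0\le i\le I$,
\begin{align}
\sum_{2\le m<0.9a}B^my_m&\le n^{-2+o(1)},\label{eq:small}\\
K\sum_{0.9a\le m\le a-i}y_m&\le n^{-(1-o(1))(\theta+i)}.\label{eq:big}
\end{align}
\end{lemma}

\begin{proof}
There are at most $\prod\binom am$ ways to choose the cells as disjoint subsets of the classes of $\pi$. The probability that they receive the prescribed labels is at most $\prod(a)_m/(n)_v$. This proves \eqref{eq:pattern}.

For \eqref{eq:small}, use $B^my_m\le(Ba^22^{m/2}/n)^m$. This is $n^{-m+o(1)}$ for $m\le40$, and at most $(n^{-0.1+o(1)})^m$ for $40<m<0.9a$.

For $m\ge0.9a$ we have $y_{m-1}/y_m\le n^{-0.8+o(1)}$. So the sum in \eqref{eq:big} is at most $2y_{a-i}\le2a^{2i}/(\mu_aq^ig_i)$. Since $1/g_i\le2^{iI}$ and $2^I=n^{o(1)}$, the claim follows from \eqref{eq:mu}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:location}, \ref{thm:gap}, and \ref{thm:second}}
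We first bound the variance in terms of the mean.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
For every graph fix a colouring $\pi$ with $\chi$ classes. Adding an edge outside $M(\pi)$ does not change $\chi$, and adding one in $M(\pi)$ raises it by at most $1$. So Lemma \ref{lem:var} applies with $F=\chi$ and $M=M(\pi)$.

Let $n_j$ be the number of classes of size $j$ in $\pi$. The sequence $(n_j)$ is an integer partition of $n$, so it has at most $\eee^{3\sqrt n}$ possible values. Given this sequence, there are $n!/\prod_j(j!^{n_j}n_j!)$ possibilities for $\pi$. Hence
$$
H(M)-\E|M|\log2\le3\sqrt n+\E\log\Big(\frac{n!}{n^n}\prod_j\frac{\mu_j^{n_j}}{n_j!}\Big).
$$
Use $n_j!\ge(n_j/\eee)^{n_j}$ for $j\le a$, and $\mu_j^{n_j}/n_j!\le\eee^{\mu_j}$ for $j>a$. With $k'_i:=n_{a-i}$, we obtain from \eqref{eq:mu} that
$$
\tfrac12\V(\chi)\le\E\Phi(k')+O(\mu+\sqrt n).
$$
We bound $\Phi(k')$ by \eqref{eq:tangent}. In the first term, $\sum_ik'_i\le\chi$. In the second, $n-\sum_i(a-i)k'_i$ counts the vertices in classes larger than $a$. Each of them lies in an independent $\alpha$-set, so their expected number is at most $\alpha\mu$. In the third, $k'_0\le N$, so this term has expectation at most $O(L)$ by Lemma \ref{lem:packing}. Since $\gamma\alpha=O(L^2)$, the theorem follows.
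\end{proof}

Next comes the second moment. Like \cite{Hec18} and \cite{HP}, we distinguish small, intermediate and large overlaps. As we only need the order of its logarithm, rough counting suffices in each range.

\begin{proof}[Proof of Theorem \ref{thm:second}]
Put $x_0:=ak_0/n=\zeta_0+o(1)$ and $w_0:=\log(\eee\mu_a/k_0)$. Then
\begin{equation}\label{eq:w0}
\eee^{w_0}\asymp\mu,\qquad\psi(k_0)=w_0-af(x_0)/x_0\ge0 .
\end{equation}
We apply Lemma \ref{lem:two} with
$$
t:=0\quad\text{if }\psi(k_0)\ge4,\qquad t:=L\quad\text{if }\psi(k_0)<4 .
$$
Since $\kappa\log(4/3)<0.84$, the bounds \eqref{eq:small}, \eqref{eq:big} and \eqref{eq:range} show that
\begin{equation}\label{eq:eta}
\eta:=K\Big(\sum_{2\le m<0.9a}4^my_m+\sum_{0.9a\le m<a}(4/3)^my_m\Big)\le\frac1\mu .
\end{equation}
Let $v_b$ be the total size of the big cells, and put $\delta:=2^{-20}$.

\step{Step 1: The cost of the penalty.} We claim that $t\,\E Y=O(n/\mu)$. We may assume $\psi(k_0)<4$. Let $S$ be a uniform $a$-subset of $[n]\setminus A$. Then
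$$
\E Y\le\mu_a(1-x_0)^a\,\E\prod_{D\in\pi}2^{\binom{|S\cap D|}2}.
$$
The set $S$ meets only classes of size less than $a$. Also $n-|A|-a\ge3n/4$ by Lemma \ref{lem:middle}. So $S$ contains $v$ given vertices with probability at most $(a)_v(4/(3n))^v$. Summing over the intersections of size at least two, as in the proof of \eqref{eq:pattern}, bounds the last expectation by $(1+\eta/K)^K\le2$.

By \eqref{eq:fprime} and \eqref{eq:w0}, $(1-x_0)^a\le\eee^{-2w_0+8}=O(\mu^{-2})$. Thus $\E Y=O(n/(L\mu))$, as claimed.

\step{Step 2: Typical pairs.} Here we treat the pairs with $v_b\le n/4$. We claim that
\begin{equation}\label{eq:typical}
\E\big[2^R\eee^{-t\nu};\,v_b\le n/4\big]\le\eee^{Cn/\mu}.
\end{equation}
Assign to $\pi'$ the pattern of all its cells of size at least two. Let $\ell$ be the number of full cells, and put $r:=k_0-\ell$. Splitting $(n)_v$ into three factors and using \eqref{eq:falling}, we get
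\begin{equation}\label{eq:split}
\frac{n^v}{(n)_v}\le\eee^{nf(a\ell/n)}\,(4/3)^{v_b-a\ell}\,4^{v-v_b}.
\end{equation}
Insert this into \eqref{eq:pattern} and sum over patterns. The full cells contribute
$$
T_\ell:=\binom{k_0}\ell^2\ell!\,\mu_a^{-\ell}\,\eee^{nf(a\ell/n)}.
$$
The other cells contribute a factor of at most $(1+\eta/K)^K\le\eee^\eta$ for each label. So the pairs with $\ell$ full cells contribute at most $\eee^{K\eta}T_\ell$, and $K\eta\le n/\mu$.

Since $f(x)/x^2$ increases, \eqref{eq:w0} gives $nf(a\ell/n)\le(w_0-\psi(k_0))\ell^2/k_0$. For $\ell\le k_0/L$ this is $O(\ell)$. Hence
$$
\sum_{\ell\le k_0/L}T_\ell\le\sum_\ell\frac1{\ell!}\Big(\frac{Ck_0^2}{\mu_a}\Big)^\ell\le\eee^{Cn/\mu}.
$$
For larger $\ell$ we use $\ell!\le\eee k_0(k_0/\eee)^\ell$, which gives
\begin{equation}\label{eq:T}
T_\ell\le\eee k_0\binom{k_0}\ell^2\exp\Big(-w_0\frac{\ell r}{k_0}-\psi(k_0)\frac{\ell^2}{k_0}\Big).
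\end{equation}
If $j:=\min(\ell,r)>k_0/L$, then $T_\ell\le\eee k_0(\eee L)^{2j}\eee^{-w_0j/2}\le1$.

There remains the range $r\le k_0/L$. If $\psi(k_0)\ge4$, then \eqref{eq:T} gives $T_\ell\le\eee k_04^{k_0}\eee^{-2k_0}\le1$. If $r\le n/(L\mu)$, it gives $T_\ell\le\eee k_0^{2r+1}\le\eee^{Cn/\mu}$. So assume that $t=L$ and $n/(L\mu)<r\le k_0/L$. Then \eqref{eq:T} and \eqref{eq:w0} give
$$
T_\ell\le\eee k_0\Big(\frac{Ck_0^2}{r^2\mu}\Big)^r .
$$
This is where the penalty is needed. Consider one of the $r$ classes of $\pi'$ of size $a$ that are not full cells. There are three possibilities.
\begin{enumerate}
\item[(i)] It contains a cell of size at least two. The total weight of these choices is at most $\eee^\eta-1\le2/\mu$.
\item[(ii)] It contains no such cell, but meets $A$. Then it forms a cell of size one with one of the $r$ unshared classes of $\pi$ of size $a$. We add one such cell to the pattern. The bounds \eqref{eq:pattern} and \eqref{eq:split} still apply, and the total weight of these choices is at most $4ry_1=4ra^2/n$.
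\item[(iii)] It is disjoint from $A$. Then it carries the penalty $\eee^{-t}=1/n$.
\end{enumerate}
The three weights add up to at most $7ra^2/n$, and this replaces the factor $\eee^\eta$ for each of the $r$ labels. So these pairs contribute at most
$$
\eee^{K\eta}\,T_\ell\Big(\frac{7ra^2}n\Big)^r\le\eee^{n/\mu}\,\eee k_0\Big(\frac{Cn}{r\mu}\Big)^r\le\eee^{C'n/\mu}.
$$
Summing over $\ell$ proves \eqref{eq:typical}.

\step{Step 3: Atypical pairs with intermediate overlap.} Suppose that $v_b>n/4$ and that there are at most $(1-\delta)K$ big cells. Let $\mathcal T$ be the set of labels whose class contains a big cell, and put $u:=|\mathcal T|/K$. Then $v_b\le a|\mathcal T|=(u+o(1))n$. Hence $u\ge1/5$ and $v_b\le(1-\delta/2)n$. By \eqref{eq:falling},
$$
\frac{n^v}{(n)_v}\le\eee^{nf(u)+o(n)}\,(2\eee/\delta)^{v-v_b}.
$$
Sum \eqref{eq:pattern} over all patterns with a given $\mathcal T$. By \eqref{eq:small}, the small cells contribute at most $\exp(K^2n^{-2+o(1)})=\eee^{o(n)}$. For the big cells we use \eqref{eq:big}, and we note that $L\sum_ik_i(\theta+i)=O(n)$. The result is at most
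$$
\exp\Big(nf(u)-L\sum_{D'\in\mathcal T}(\theta+i(D'))+o(n)\Big).
$$
As $KL\sim n/\kappa$, Lemma \ref{lem:middle} bounds this by $\exp(-c_\delta n/\kappa+o(n))$. There are only $2^K=\eee^{o(n)}$ sets $\mathcal T$. Thus these pairs contribute $o(1)$ to $\E\,2^R$.

\step{Step 4: Atypical pairs with large overlap.} Suppose now that there are $K-r$ big cells, where $r<\delta K$. In this step partitions are unlabelled. The big cells match $K-r$ classes of $\pi$ with $K-r$ classes of $\pi'$. For $S\subset[n]$ let $s(S)$ be the number of pairs in $S$ that are not in $M(\pi)$. The contribution of these $\pi'$ to $\E\,2^R$ is
\begin{equation}\label{eq:near}
\frac1{\E Z}\sum_{\pi'}\prod_{D'\in\pi'}2^{-s(D')}.
\end{equation}
We encode $\pi'$ by three pieces of data:
\begin{enumerate}
\item[(i)] the $r$ unmatched classes of $\pi$, whose union we call $U$;
\item[(ii)] the set $J$ of pairs $(p,D)$ such that $D\in\pi$ is matched with some $D'$ and $p\in D'\setminus D$;
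\item[(iii)] the unmatched classes $S_1,\dots,S_r$ of $\pi'$.
\end{enumerate}
These data determine $\pi'$, because every vertex not listed in (ii) or (iii) belongs to the partner of its class in $\pi$. The matched classes satisfy $\sum s(D')\ge0.9a|J|$.

At least $r(a-I)-|J|$ vertices of $U$ lie in $\bigcup_lS_l$. Therefore $\sum_l|S_l\setminus U|\le rI+|J|$. Put
$$
x:=\max(ra/n,\ n^{-1/20})\le2\delta .
$$
Since $x\le1$, the product in \eqref{eq:near} is at most
\begin{equation}\label{eq:encode}
\big(2^{-0.9a}/x\big)^{|J|}\prod_{l=1}^r\Big(x^{-I}\,2^{-s(S_l)}\,x^{|S_l\setminus U|}\Big).
\end{equation}
The sum of the first factor over all $J$ is at most
$$
\exp(nK2^{-0.9a}/x)\le\exp(n^{1/4+o(1)}).
$$

For the other factors fix $U$ and $j=a-i$, and put $z:=j/(xn)$. Let $z_D:=z$ for $D\subset U$, and $z_D:=xz$ otherwise. Summing over the $j$-sets $S$ that meet each class of $\pi$ in fewer than $0.9a$ vertices, we get
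$$
\sum_S2^{-s(S)}x^{|S\setminus U|}\le2^{-\binom j2}z^{-j}\prod_{D\in\pi}\Big(1+|D|z_D+\sum_{2\le m<0.9a}(az2^{m/2})^m\Big).
$$
We have $\sum_D|D|z_D\le2j$. Moreover, $az\le n^{-0.95+o(1)}$ and $2^{m/2}\le n^{0.9}$. Treating $m\le100$ and $m>100$ separately, we see that the inner sum is at most $n^{-1.9+o(1)}$. Hence
$$
\sum_S2^{-s(S)}x^{|S\setminus U|}\le2\eee^{2j}x^j\mu_j\le n^{8+i}x^{a-I},
$$
where we used $2\eee^{2a}\le n^6$ and $\mu_{a-i}\le n^{2+i}$.

For $r\ge1$ let $\bar\imath$ be the average of the numbers $i(S_l)$. Since $\sum_i2^ik_i\le33K$, Jensen's inequality gives $\bar\imath\le\log_2(33K/r)$. Also $\bar\imath\le I$. For either value of $x$ it follows that $\bar\imath\le\log_2(1/x)+6$.

There are at most $n^{2r}$ choices for $U$ and for the sizes of $S_1,\dots,S_r$. So the sum of the second factor in \eqref{eq:encode} over the data (i) and (iii) is at most
$$
\big(n^{16+\log_2(1/x)}x^{a-2I}\big)^r=\big(n^{16-(1-o(1))\log_2(1/x)}\big)^r\le2^{-r}.
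$$
Here we used $a-2I\sim2\log_2n$ and $\log_2(1/x)\ge19$. Summing over $r$ and using \eqref{eq:EZ}, we conclude that \eqref{eq:near} is at most $\exp(n^{1/3})$.

\medskip
Steps 2, 3 and 4 cover all pairs and give $\log\E[2^R\eee^{-t\nu}]=O(n/\mu+n^{1/3})$. Together with Step 1 and Lemma \ref{lem:two}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:location}]
A partition $\pi\in\mathcal P$ becomes a colouring if, for each edge in $M(\pi)$, we move one endpoint to a class of its own. Therefore
$$
\chi\le K+\min_{\pi\in\mathcal P}\sum_{e\in M(\pi)}\vep_e .
$$
Lemma \ref{lem:repair}, applied to $\mathcal M=\{M(\pi):\pi\in\mathcal P\}$, and Theorem \ref{thm:second} give
$$
\E\chi\le K^*+C(n/\mu+n^{1/3}).
$$
Insert this into Theorem \ref{thm:gap} and use $\sqrt n\le\mu+n/\mu$. This proves Theorem \ref{thm:main}. Since a variance is non-negative, Theorem \ref{thm:gap} also gives $\E\chi\ge K^*-C(\mu+\sqrt n)$. This proves Theorem \ref{thm:location}.
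\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zigzag}]
Under \eqref{eq:range}, Theorem \ref{thm:main} gives $\V(\chi)\le2CL^2n^{2\lambda}$. If \eqref{eq:range} fails, the vertex exposure martingale \cite{SS} gives $\V(\chi)\le n\le n^{2\lambda+\theta_0}$. As $\theta_0$ is arbitrary, $\V(\chi)\le n^{2\lambda+o(1)}$. The statement about intervals follows from Chebyshev's inequality.

Finally, let $x\in[1/2,1)$. Since $\alpha_0\to\infty$ and its increments tend to zero, there is a sequence of $n$ with $\theta(n)\to x$. The numbers $n'$ in \eqref{eq:HR} then also satisfy $\theta(n')\to x$. Along them, the upper bound just proved and the lower bound \eqref{eq:HR} have the same exponent $x$.
\end{proof}

\begin{remark}
We have not proved the second part of the Zigzag Conjecture. For $\theta\ge1/2$, our bound is matched up to a power of $\log n$ at the values $n'$ in \eqref{eq:HR}, but a lower bound for every $n$ is missing. For $\theta<1/2$ we have no matching lower bound. Theorem \ref{thm:location} locates $\chi$ on the scale of the conjectured variance. A lower bound, or the Gaussian limit predicted in \cite{HR}, would seem to require knowing how $\chi$ responds to the numbers of independent sets of sizes $\alpha$ and $\alpha-1$ on the scale of the standard deviation.
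\end{remark}

\end{document}
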